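\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathscr{S}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Norm inflation in non-Lipschitz spaces]
{Norm inflation for the 3D Euler equations in function spaces that do not control the Lipschitz norm}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Lipschitz regularity is necessary for local well-posedness of the three-dimensional Euler equations. Consider any norm of the velocity or of the vorticity which has the Fatou property, is translation invariant, and is stable under linear changes of variables. If the norm satisfies a short-time a priori bound, then either it has differential order zero, as the energy does, or it controls the supremum of the velocity gradient. Every other norm inflates from smooth compactly supported data. If such a norm also dominates the energy, then for generic data no weak solution obeying the energy inequality stays in the space for a positive time. The proof uses no description of the norm beyond these invariances.
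\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem for an ideal incompressible fluid in $\R^3$,
\begin{equation}\label{E}
u_t+u\cdot\nabla u=-\nabla p,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
A divergence free $u_0\in H^\infty=\bigcap_m H^m$ generates a unique solution in $C([0,T^*),H^\infty)$ with a maximal time $T^*=T^*(u_0)$. Solving \eqref{E} in a larger space requires bounds for these solutions in the norm of that space. Such bounds are available in H\"older and Sobolev spaces \cite{MB,KP}, in Besov spaces \cite{V,Ch,PP,BCD}, in Triebel--Lizorkin spaces \cite{CMZ,GL,PH} and in spaces of generalized smoothness \cite{HR}. Continuity of the solution map, which Hadamard's notion of well-posedness also demands, is more delicate. Misio{\l}ek and Yoneda \cite{MY} showed that it fails in $C^{1,\alpha}$ and holds in the little H\"older space; see \cite{GLY} for Besov spaces. In all these results the space consists of Lipschitz vector fields.

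Below the Lipschitz class, ill-posedness has been established one family of spaces at a time. Bardos and Titi \cite{BT} used shear flows to treat $C^\alpha$. Bourgain and Li \cite{BL1,BL3} settled the borderline spaces $W^{n/p+1,p}$ and $B^{n/p+1}_{p,q}$ for $1<p<\infty$ and $q>1$. Simpler proofs are in \cite{EJ,JK}, and planar spaces approaching the endpoint $B^2_{2,1}$ are studied in \cite{MY}. Luo \cite{Lu1} proved norm inflation in $H^s(\R^3)$ for $0<s<5/2$, and Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} obtained a continuous loss of supercritical regularity. Bang and Cheskidov \cite{BC} found the sharp Lorentz condition for axisymmetric flows. In the plane, Shikh Khalil \cite{SK1,SK2} treated $B^1_{\infty,q}$ and vorticity in $BMO$. A recent survey of the borderline cases is in \cite{DJ}. In each of these works the data are designed for the norm in question.

These results suggest that the Lipschitz condition is necessary in general. In two dimensions this is false, since every $L^p$ norm of the vorticity is conserved and Yudovich's theory \cite{Yu} applies to non-Lipschitz flows. Our aim is to prove that in three dimensions it is true.

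We call a functional on the tempered distributions on $\R^3$ an \emph{invariant norm} if it has the form
\begin{equation}\label{fatou}
\|f\|_X=\sup_{\varphi\in\mathscr F}|\langle f,\varphi\rangle|\in[0,\infty]
\end{equation}
for some set $\mathscr F$ of real Schwartz functions, and if
\begin{enumerate}
\item[(a)] $0<\|f\|_X<\infty$ for every nonzero $f\in\Sc$;
\item[(b)] $\|f(\cdot-y)\|_X=\|f\|_X$ for every $y\in\R^3$;
\item[(c)] $\|f\circ A\|_X\le C_A\|f\|_X$ for $A\in GL_3(\R)$, with $C_A$ bounded on compact sets.
\end{enumerate}
Formula \eqref{fatou} expresses the Fatou property, that is, lower semicontinuity in $\Sc'$. Up to equivalence on smooth functions, the definition covers the H\"older, Dini, Sobolev, Besov and Triebel--Lizorkin norms and their Lorentz, Orlicz and Morrey variants. It also covers $BMO$, the Fourier--Lebesgue and modulation norms, and intersections of any of these. We do not assume that $X$ has a Littlewood--Paley description or that singular integrals act on it.

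For a vector field, $\|\cdot\|_X$ means the largest norm of a component. We measure a flow through its velocity or through its vorticity. Each choice comes with an auxiliary invariant norm $Y$ on scalars:
\begin{align}
\|u\|&=\|u\|_X, & \|f\|_Y&=\|f\|_X, \tag{V}\\
\|u\|&=\|\curl u\|_X, & \|f\|_Y&=\|\nabla f\|_X. \tag{W}
\end{align}
Fix a real radial $\phi\in\Sc$ with $\phi(0)=1$ whose Fourier transform is supported in the unit ball. We say that $\|\cdot\|$ has \emph{order zero} if
\[
\lim_{N\to\infty}\frac{\log\|\phi(x) e^{iNx_1}\|_Y}{\log N}=0 .
\]
For a velocity norm with $s$ derivatives, such as $H^s$ or $B^s_{p,q}$, this limit equals $s$. Let $C^\infty_{c,\sigma}$ denote the smooth, compactly supported, divergence free fields.

\begin{theorem}\label{T1}
Let $\|\cdot\|$ be given by {\rm(V)} or {\rm(W)} for an invariant norm $X$, and assume that it does not have order zero. Suppose that there is no constant $C$ such that
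\begin{equation}\label{lip}
\|\nabla u\|_\infty\le C\|u\|\qquad\text{for all } u\in C^\infty_{c,\sigma}.
\end{equation}
Then for every $\varepsilon>0$ there are $u_0\in C^\infty_{c,\sigma}$ and $0<t<\min\{\varepsilon,T^*(u_0)\}$ with
\[
\|u_0\|<\varepsilon\qquad\text{and}\qquad \|u(t)\|>1/\varepsilon .
\]
In case {\rm(V)} it is enough that $\|\nabla f\|_\infty\le C\|f\|_X$ fail for scalar $f\in\Sc$.
\end{theorem}

Thus no norm of this kind supports a three-dimensional analogue of Yudovich's theory. For norms that dominate the energy, solutions even fail to exist for most data.

\begin{theorem}\label{T2}
Under the hypotheses of Theorem \ref{T1}, suppose also that $\|u\|_{L^2}\le C\|u\|$ on $C^\infty_{c,\sigma}$. Let $\mathscr X\subset L^2$ be the completion of $C^\infty_{c,\sigma}$ under $\|\cdot\|$. There is a dense $G_\delta$ set of $u_0\in\mathscr X$ with the following property. For every $T>0$, every weak solution $u\in C_w([0,T],L^2)$ of \eqref{E} with $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$ satisfies
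\[
\operatorname*{ess\,sup}_{0<t<T}\|u(t)\|=\infty .
\]
\end{theorem}

The known criteria for embedding into the Lipschitz functions \cite{ST} give the following special case of Theorem \ref{T1}.

\begin{cor}\label{C}
Let $s\ne0$ and $1\le p,q\le\infty$. Norm inflation occurs in $B^s_{p,q}(\R^3)$ if $s<1+3/p$, or if $s=1+3/p$ and $q>1$. For $p<\infty$ it occurs in $F^s_{p,q}(\R^3)$ if $s<1+3/p$, or if $s=1+3/p$ and $p>1$.
\end{cor}

The remaining indices with $s\neq0$ are those of the local theory cited above. Corollary \ref{C} overlaps with \cite{BL1,BL3,JK,Lu1}, and the works quoted earlier contain finer information in their particular spaces, such as non-existence for compactly supported data. The point of Theorems \ref{T1} and \ref{T2} is that they hold for all invariant norms.

\begin{remark}
Some exception at order zero is unavoidable, because the $L^2$ norm is conserved. We do not determine which other norms of order zero obey a priori bounds. For growth of $L^p$ norms see Chen and Xie \cite{CX}.
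\end{remark}

\begin{remark}
Condition \eqref{lip} is not sufficient for well-posedness, as the spaces $C^k$ show \cite{BL2,EM}. Our proof yields a second necessary condition, Lemma \ref{swirl}. It is violated by the $C^1$ norm, so it recovers norm inflation in $C^1(\R^3)$.
\end{remark}

Since the norm is unknown, we cannot design data for it. We assume an a priori bound instead, and deduce \eqref{lip} in three steps.

The first step uses the shear flows of DiPerna and Majda \cite{DM}, which also appear in \cite{BT,MY}. They show that a norm which is not of order zero dominates the Zygmund seminorm. Mixing and unmixing a passive component in this way is an idea of Luo \cite{Lu1,Lu2}.

The second step shows that flow maps are uniformly bi-Lipschitz. As in \cite{BL1,MY} we add a high-frequency perturbation, which we follow with the amplitude equation of \cite{FV,LH}. The new point is to compare two polarizations of the same wave packet, so that the unknown norm cancels.

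The third step turns a failure of \eqref{lip} into a flow with large deformation. The constructions in \cite{BL1,EJ,JK,BC} use vorticity with a favorable sign. Here we must work with whatever radial profile the norm supplies, and it may oscillate arbitrarily across scales. Flows with swirl bound its quadratic variation. The change of variables of Doss and Sussmann \cite{Do,Su}, borrowed from stochastic differential equations, then makes the oscillations harmless.

Section \ref{S2} contains the preliminaries, and the three steps occupy Sections \ref{S3}, \ref{S4} and \ref{S5}. The theorems are proved in Sections \ref{S6} and \ref{S7}. A stability estimate is proved in the Appendix.

\section{The basic setup: invariant norms and wave packets}\label{S2}

We write $\langle f,g\rangle=\int f\bar g$, $\|\cdot\|_p$ for the $L^p$ norm, $[\cdot]_\alpha$ for the H\"older seminorm and $\mathbb P$ for the Leray projection. For a matrix $A$, $|A|$ is the operator norm and $\cond A=|A||A^{-1}|$. The vorticity is $\omega=\curl u$ and the flow map is $\eta(t,\cdot)$, so that
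\begin{equation}\label{cauchy}
\omega(t,\eta(t,y))=\nabla\eta(t,y)\,\omega_0(y).
\end{equation}
We use the criterion of \cite{BKM}: a solution continues as long as $\omega$ is bounded.

By \eqref{fatou}, an invariant norm is lower semicontinuous on $\Sc'$ and obeys Minkowski's integral inequality. By the Banach--Steinhaus theorem it is continuous on $\Sc$. Property (b) gives $\|k*f\|_X\le\|k\|_1\|f\|_X$. Property (c) gives
\begin{equation}\label{sim}
\|O^{-1}u\circ O\|\le C\|u\|\quad(O\in O(3)),\qquad
\|u(e^\tau\cdot)\|\le Ce^{C|\tau|}\|u\|\quad(\tau\in\R).
\end{equation}
Let $P_N$ be the rescaling of a fixed smooth annular Fourier cutoff, equal to one for $N/2\le|\xi|\le2N$. For divergence free $u\in H^\infty$ and all $N>0$,
\begin{equation}\label{sand}
\|u\|\le C\|u\|_Y,\qquad \|P_Nu\|_Y\le C\|u\|.
\end{equation}
In case (W) the second bound holds because $\nabla P_Nu$ is the convolution of $\curl u$ with a kernel whose $L^1$ norm does not depend on $N$.

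Consider the a priori bound
\begin{equation}\label{H}\tag{H}
\|u(t)\|\le K\|u_0\|\qquad\text{whenever } 0\le t<T^*(u_0)\text{ and } Kt\|u_0\|<1 .
\end{equation}
Suppose that for every $K\geq1$ it fails for some $u_0\in C^\infty_{c,\sigma}$. Using the symmetry $u\mapsto\lambda u(\lambda t,x)$ we can arrange $\|u_0\|=K^{-1/2}$, and then $t<K^{-1/2}$ and $\|u(t)\|>K^{1/2}$. This is the conclusion of Theorem \ref{T1}. Therefore, \emph{in Sections \ref{S3}--\ref{S6} we assume that \eqref{H} holds on $C^\infty_{c,\sigma}$ for some $K\ge1$ and that $\|\cdot\|$ does not have order zero}, and we prove \eqref{lip}. Constants may depend on $X$ and $K$.

Let $\Sc_\sigma$ be the closure of $C^\infty_{c,\sigma}$ in $\Sc$. It contains the curl of every Schwartz field. By continuous dependence in $H^3$ and lower semicontinuity, \eqref{H} extends to $u_0\in\Sc_\sigma$.

An \emph{envelope} is a function $\psi$ with $\hat\psi\in C_c^\infty$. For $R>0$ put
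\[
\psi_R(x)=\psi(x/R)\,e^{ix_1},\qquad w(N,R)=\|\phi_R(N\cdot)\|_Y .
\]
The next lemma bounds the norm of a function from below by one of its wave packet coefficients. Its proof, an average over affine maps, is in the spirit of coorbit theory \cite{FG}.

\begin{lem}\label{rank}
Let $\psi,\chi$ be envelopes with Fourier supports in $\{|\xi|\le\ell\}$. If $A\in GL_3(\R)$, $R\ge8\ell\cond A$ and $f\in L^2$, then
\[
|\langle f,\psi_R\circ A\rangle|\;\|\chi_R\circ A\|_Y\le CR^3|\det A|^{-1}\|f\|_Y .
\]
The constant does not depend on $A$ or $R$. It is uniform when $\hat\psi,\hat\chi$ range over a bounded subset of $C_c^\infty$.
\end{lem}

\begin{proof}
For $z\in\R^3$ let $T_z\xi=\xi+\xi_1z$ and
\[
m_z(\xi)=\xi_1^3\,\widehat{\chi_R}(\xi)\,\overline{\widehat{\psi_R}(T_z\xi)} .
\]
Both Fourier transforms are supported in $|\xi-e_1|\le\ell/R\le1/8$. Hence $m_z=0$ unless $|z|\le3\ell/R$. The functions $\zeta\mapsto R^{-6}m_z(e_1+\zeta/R)$ form a bounded subset of $C_c^\infty$, so $\|\check m_z\|_1\le CR^6$. The substitution $\xi'=T_z\xi$, $d\xi'=\xi_1^3dz$, gives
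\[
\int m_z(\xi)\hat f(T_z\xi)\,dz=(2\pi)^3\langle f,\psi_R\rangle\,\widehat{\chi_R}(\xi).
\]
Apply this to $f\circ A^{-1}$, invert the Fourier transform and evaluate at $Ax$:
\[
(2\pi)^3|\det A|\,\langle f,\psi_R\circ A\rangle\,\chi_R(Ax)
=\iint\check m_z(y)\,f\big(A^{-1}T_z^{-\top}(Ax-y)\big)\,\frac{dy\,dz}{\det T_z}.
\]
Since $|A^{-1}T_z^{\top}A-I|\le|z|\cond A\le3/8$, the linear maps on the right lie in a fixed compact subset of $GL_3(\R)$. The lemma follows from (b), (c) and Minkowski's inequality.
\end{proof}

We record three consequences, for $R$ as in the lemma. Taking $f=\psi_R\circ A$ with $\psi\ne0$ gives
\begin{equation}\label{env}
\|\chi_R\circ A\|_Y\le C_{\psi,\chi}\|\psi_R\circ A\|_Y .
\end{equation}
Next, a function $\chi(x/R)e^{ik\cdot x}$ with $k\ne0$ equals $\tilde\chi_R\circ B$ for an envelope $\tilde\chi$ and a similarity $B$, both independent of $R$. So, for $\chi\neq0$, all $N>0$ and $R$ large in terms of $\chi$ and $k$,
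\begin{equation}\label{freq}
C_{\chi,k}^{-1}\,w(N,R)\le\|\chi(Nx/R)e^{iNk\cdot x}\|_Y\le C_{\chi,k}\,w(N,R).
\end{equation}
Finally, if $\ell=1$, the spectrum of $\psi_R\circ A$ lies within distance $N/8$ of $A^\top e_1$, where $N=|A^\top e_1|$. Taking $f=P_Nu_j$ and using \eqref{sand}, we get for divergence free $u\in H^\infty$
\begin{equation}\label{low}
|\langle u_j,\psi_R\circ A\rangle|\;\|\phi_R\circ A\|_Y\le C_\psi R^3|\det A|^{-1}\|u\| .
\end{equation}

Approximate solutions will be corrected with the following lemma, proved in the Appendix.

\begin{lem}\label{stab}
Given $\Lambda,T>0$ there are $\delta_0,C>0$ with the following property. Let $\bar u\in C^1([0,T],H^\infty)$ be divergence free, with $\|\nabla\bar u\|_\infty+[\nabla\bar u]_{1/2}\le\Lambda$ and
\[
\delta:=\sup_{0\le t\le T}\|\mathbb P(\bar u_t+\bar u\cdot\nabla\bar u)\|_4\le\delta_0 .
\]
Then the solution $u$ of \eqref{E} with $u_0=\bar u(0)$ exists on $[0,T]$, and $\|u(t)-\bar u(t)\|_4\le C\delta$ there.
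\end{lem}

\section{A modulated shear flow}\label{S3}

When $w(N,R)$ is much smaller than $N$, the bound \eqref{H} covers many turnover times of a packet of frequency $N$. In that time a shear can change the frequency by a large factor without changing the amplitude.

\begin{lem}\label{mix}
There is a constant $K_1\geq1$ with the following property. For each integer $M\ge1$ there are $\varepsilon_M,R_M>0$ such that, with $\mu=\sqrt{1+M^2}$,
\[
R\ge R_M,\quad w(N,R)\le\varepsilon_MN\qquad\Longrightarrow\qquad
K_1^{-1}\le\frac{w(\mu N,\mu R)}{w(N,R)}\le K_1 .
\]
\end{lem}

\begin{proof}
In this proof $C$ does not depend on $M$. Let $(m,m')$ be $(M,0)$ or $(0,M)$, and set
\[
p_m(x)=\phi(x/R)e^{i(x_1+mx_2)},\qquad w_m=\|p_m(N\cdot)\|_Y .
\]
Then $w_0=w(N,R)$. Since $\phi$ is radial, $p_M(N\cdot)$ is a rotation of $\phi_{\mu R}(\mu N\cdot)$. It therefore suffices to prove $w_{m'}\le Cw_m$ in both cases.

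Choose an odd real trigonometric polynomial $f(z)$ close to $z$ in $L^1(-\pi,\pi)$, and then $\chi=\phi(\cdot/L)$ with $L$ large, so that
\begin{equation}\label{saw}
\frac M{2\pi}\int_{\R^3}\int_{-\pi}^\pi\phi(y)^2\,|z-\chi(y)f(z)|\,dz\,dy\le\frac12\|\phi\|_2^2 .
\end{equation}
Let $F$ be the mean zero primitive of $f$. Let $\beta$ be a small number with the sign of $m-m'$, and put $T=(m-m')/\beta$. Define
\[
\bar u=\curl\Big\{\beta\chi(x/R)F(x_2)\,e_3+\phi(x/R)\sin\big(x_1+mx_2-\beta t\chi(x/R)f(x_2)\big)e_2\Big\}.
\]
By \eqref{freq} and \eqref{sand}, for $R$ large,
\[
\|\bar u(0,N\cdot)\|\le C\big(1+C_M|\beta|+C_MR^{-1}\big)w_m .
\]
Fix $\beta$ with $C_M|\beta|\le1$. Then $T$ depends only on $M$, and $\|\bar u(0,N\cdot)\|\le Cw_m$ for $R$ large.

We have $\bar u=V(t,x/R,x)+R^{-1}V'(t,x/R,x)$, where
\[
V(t,y,x)=\Big(\beta\chi(y)f(x_2),\ 0,\ \phi(y)\cos\big(x_1+mx_2-\beta t\chi(y)f(x_2)\big)\Big).
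\]
Both $V$ and $V'$ are smooth, periodic in $x$, Schwartz in $y$ and independent of $R$. For each $y$, the field $V$ is a shear flow solving $V_t+V\cdot\nabla_xV=0$. Hence $\|\bar u_t+\bar u\cdot\nabla\bar u\|_4\le C_MR^{-1/4}$ on $[0,T]$. For $R$ large, Lemma \ref{stab} gives a solution $u$ on $[0,T]$ with the same data and $\|u-\bar u\|_4\le C_MR^{-1/4}$.

Since $\|p_{m'}\|_{4/3}=CR^{9/4}$, the difference $u-\bar u$ contributes at most $C_MR^2$ to $\langle u_3(T),p_{m'}\rangle$. Averaging over the periodic variable, we find
\[
\lim_{R\to\infty}R^{-3}\langle u_3(T),p_{m'}\rangle
=\frac1{4\pi}\int_{\R^3}\int_{-\pi}^\pi\phi(y)^2e^{i(m-m')(z-\chi(y)f(z))}\,dz\,dy .
\]
By \eqref{saw} the limit has modulus at least $\frac14\|\phi\|_2^2$. So \eqref{low} gives $w_{m'}\le C\|u(T,N\cdot)\|$ for $R\ge R_M$ and all $N$.

Finally, $u(Nt,Nx)$ solves \eqref{E} with data in $\Sc_\sigma$ of norm at most $Cw_m$. Since $w_m\le C_M\varepsilon_MN$ by \eqref{freq}, we may apply \eqref{H} at time $T/N$ if $\varepsilon_M$ is small. This yields $\|u(T,N\cdot)\|\le CKw_m$.
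\end{proof}

\begin{prop}\label{zyg}
There are $c>0$ and $R_0\geq8$ such that
\begin{equation}\label{wN}
w(N,R)\ge cN\qquad\text{for all } N>0,\ R\ge R_0 .
\end{equation}
Moreover, if $\varphi\in\Sc$ is orthogonal to all affine functions, then
\begin{equation}\label{zygm}
|\langle u_j,\varphi(\cdot/r)\rangle|\le C_\varphi r^4\|u\|\qquad(r>0)
\end{equation}
for every divergence free $u\in H^\infty$.
\end{prop}

\begin{proof}
Suppose that \eqref{wN} fails for all $c$ and $R_0$. Take $M$ with $\mu\ge K_1$, and choose $N,R$ satisfying the hypotheses of Lemma \ref{mix}. Then $\mu N,\mu R$ satisfy them too. By induction,
\[
K_1^{-j}\le \frac{w(\mu^jN,\mu^jR)}{w(N,R)}\le K_1^j\qquad(j\ge0).
\]
Put $\lambda_j=\mu^jR$. A fixed dilation shows that $w(\mu^jN,\mu^jR)$ is comparable to $\|\phi e^{i\lambda_jx_1}\|_Y$, uniformly in $j$. For $1\le\tau\le\mu$, the function $\phi e^{i\tau\lambda_jx_1}$ is the dilate by $\tau$ of $\phi(x/\tau)e^{i\lambda_jx_1}$. By (c) and \eqref{env} its norm is also comparable to $\|\phi e^{i\lambda_jx_1}\|_Y$, uniformly in $j$ and $\tau$. Hence
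\[
\limsup_{\lambda\to\infty}\frac{\big|\log\|\phi e^{i\lambda x_1}\|_Y\big|}{\log\lambda}\le\frac{\log K_1}{\log\mu}.
\]
Letting $M\to\infty$ shows that the norm has order zero, contrary to our assumption.

By a partition of unity in frequency, a Littlewood--Paley kernel is a finite sum of functions $\psi_{R_0}\circ B$, where $B$ is a similarity and $\hat\psi$ is supported in the unit ball. Thus \eqref{low}, \eqref{wN} and translation invariance give $\|P_Nu\|_\infty\le CN^{-1}\|u\|$ for all $N>0$. In other words, $\|u\|_{\dot B^1_{\infty,\infty}}\le C\|u\|$. The moment conditions place $\varphi$ in $\dot B^{-1}_{1,1}$, and \eqref{zygm} follows by duality and scaling.
\end{proof}

\section{Bounded deformation of the Lagrangian flow}\label{S4}

\begin{prop}\label{BL}
There are $0<c_0<1/K$ and $M_0\geq1$ such that, for every nonzero $U_0\in\Sc_\sigma$, the solution $U$ exists on $[0,c_0/\|U_0\|]$, and on this interval its flow satisfies
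\[
\|\nabla\eta(t)\|_\infty\le M_0,\qquad\|\nabla\eta^{-1}(t)\|_\infty\le M_0 .
\]
\end{prop}

By scaling we may assume $\|U_0\|=1$. Fix $x_0\in\R^3$ and $T\le c_0$ with $T<T^*(U_0)$, where $c_0$ will be chosen below. Put
\[
x(t)=\eta(t,x_0),\qquad A(t)=\nabla\eta(t,x_0),\qquad L(t)=\nabla U(t,x(t)),
\]
so that $\dot A=LA$ and $\det A=1$. For $\xi_0\ne0$ let $\xi(t)=A(t)^{-\top}\xi_0$, and consider the amplitude equation
\begin{equation}\label{amp}
\dot b=-Lb+2\,\frac{\xi\cdot Lb}{|\xi|^2}\,\xi,\qquad b(0)\perp\xi_0 .
\end{equation}
It preserves the condition $b\perp\xi$. Let $B(\xi_0):\xi_0^\perp\to\xi(T)^\perp$ be the map $b(0)\mapsto b(T)$. The trace of $-L$ on the plane $\xi^\perp$ is $\xi\cdot L\xi/|\xi|^2=-\frac d{dt}\log|\xi|$. Hence $B(\xi_0)$ multiplies areas by $|\xi_0|/|\xi(T)|$, and
\begin{equation}\label{area}
|B(\xi_0)|^2=\frac{|\xi_0|}{|\xi(T)|}\,\cond B(\xi_0).
\end{equation}

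\begin{lem}\label{packet}
There are $c_0$ and $K_2$, independent of $U$, $x_0$ and $T$, such that for every $E\in GL_3(\R)$
\[
|B(E^\top e_1)|\;\|\phi_R\circ NEA(T)^{-1}\|_Y\le K_2\|\phi_R\circ NE\|_Y ,
\]
provided that $R$ is large in terms of $U,x_0,T,E$ and that $N\ge R^3$.
\end{lem}

\begin{proof}
Here $C'$ denotes constants that may depend on $U,x_0,T,E$, while $C$ and $C_1$ do not. Let $\xi_0=E^\top e_1$, and let $b$ solve \eqref{amp} with $|b(0)|=1$ and $|b(T)|=|B(\xi_0)|$. Set $W=\|\phi_R\circ NE\|_Y$ and $\beta=N/W$. By \eqref{wN} and (c) we have $\beta\le C'$.

We work with the rescaled solution $U^N(t,y)=NU(t,y/N)$. Put $y'=y-Nx(t)$ and
\[
p(t,y)=\phi_R\big(EA(t)^{-1}y'\big),\qquad
v=\re\curl\Big(\frac{i\,\xi\times b}{|\xi|^2}\,p\Big).
\]
The phase of $p$ is $\xi(t)\cdot y'$. Therefore
\begin{equation}\label{vexp}
v=\re\Big(bp+R^{-1}\sum_{j=1}^3 d_j(t)\,(\partial_j\phi)_R\big(EA(t)^{-1}y'\big)\Big)
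\end{equation}
with smooth vectors $d_j(t)$ independent of $R$ and $N$.

Write $O(R^{-1})$ for any function bounded by $C'R^{-1}(1+|y'|/R)^{-4}$. The operator $\partial_t+(N\dot x+Ly')\cdot\nabla$ annihilates every function of $A(t)^{-1}y'$. Also
\[
|U^N-N\dot x-Ly'|\le C'|y'|^2/N,\qquad|\nabla U^N-L|\le C'|y'|/N .
\]
Since $N\geq R^3$, it follows that
\[
v_t+U^N\cdot\nabla v+v\cdot\nabla U^N=\re\big((\dot b+Lb)p\big)+O(R^{-1}).
\]
By \eqref{amp} the vector $\dot b+Lb$ is parallel to $\xi$. As $\nabla p=i\xi p+O(R^{-1})$, the right side is a gradient up to $O(R^{-1})$. Moreover $v\cdot\nabla v=O(R^{-1})$, because $b\cdot\xi=0$. So $\bar u=U^N+\beta v$ satisfies
\[
\|\mathbb P(\bar u_t+\bar u\cdot\nabla\bar u)\|_4\le C'\beta R^{-1/4},\qquad
\|\nabla\bar u\|_\infty+[\nabla\bar u]_{1/2}\le C' .
\]
For $R$ large, Lemma \ref{stab} gives a solution $u^N$ on $[0,T]$ with data $\bar u(0)$ and $\|u^N-\bar u\|_4\le C'\beta R^{-1/4}$.

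The solution $u(t,x)=N^{-1}u^N(t,Nx)$ has data $U_0+W^{-1}v(0,N\cdot)\in\Sc_\sigma$. By \eqref{vexp} and \eqref{env}, its initial norm is at most $1+C(1+C'/R)$. For $R$ large this is at most a constant $C_1\geq1$. Choose $c_0=1/(2KC_1)$. Applying \eqref{H} to $u$ and to $U$, we get
\[
\|u(T)-U(T)\|\le K(C_1+1).
\]
On the other hand, $p$ and $\bar p$ have disjoint spectra and $\|p\|_{4/3}\le C'R^{9/4}$. Hence
\[
\Big|WN^3\big\langle u(T)-U(T),\,p(T,N\cdot)\big\rangle-\frac{R^3\|\phi\|_2^2}{2|\det E|}\,b(T)\Big|\le C'R^2 .
\]
The function $p(T,N\cdot)$ is a translate of $\phi_R\circ NEA(T)^{-1}$. For $R$ large, the last two displays and \eqref{low} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{BL}]
Write $A=A(T)$ and $\widetilde W(E)=|E^\top e_1|^{-1/2}\|\phi_R\circ NE\|_Y$. By \eqref{area}, Lemma \ref{packet} states that
\begin{equation}\label{cyc}
\big(\cond B(E^\top e_1)\big)^{1/2}\,\widetilde W(EA^{-1})\le K_2\widetilde W(E).
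\end{equation}
Also $\widetilde W(EO)\le C\widetilde W(E)$ for orthogonal $O$.

There is an orthogonal $O$ with $(A^{-1}O)^3=I$. Indeed, write $A^{-1}=O_1\Sigma O_2$ with $O_1,O_2$ orthogonal and $\Sigma$ positive diagonal. If $\Pi$ is a cyclic permutation matrix, then $(\Sigma\Pi)^3=(\det\Sigma)I=I$. So we may take $O=O_2^{-1}\Pi O_1^{-1}$.

Given $\xi_0\ne0$, choose $E_0$ with $E_0^\top e_1=\xi_0$ and put $E_{j+1}=E_jA^{-1}O$. Then $E_3=E_0$. Apply \eqref{cyc} to $E_0,E_1,E_2$ with common values of $R$ and $N$, and multiply the three inequalities. The unknown norms cancel, and since condition numbers are at least one we obtain
\[
\cond B(\xi_0)\le K_3:=(CK_2)^6\qquad\text{for every }\xi_0\ne0 .
\]

Let $\omega$ be the vorticity of $U$ along $x(t)$, and let $\zeta=\xi\times b$. For a traceless matrix $L$ we have $L^\top\xi\times b+\xi\times L^\top b=-L(\xi\times b)$. Together with $(L-L^\top)b=\omega\times b$, this gives
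\[
\dot\zeta=L\zeta+(\xi\cdot\omega)\,b .
\]
By \eqref{cauchy}, $\xi\cdot\omega$ is constant. Thus $\zeta(T)=A\zeta(0)$ whenever $\xi_0\perp\omega(0)$. Since $|\zeta|=|\xi||b|$, the restriction of $A$ to such a plane $\xi_0^\perp$ has condition number at most $K_3$.

Fix a unit vector $e_*$ whose span contains $\omega(0)$. Every unit vector $e$ lies in a plane containing $e_*$, so $K_3^{-1}\le|Ae|/|Ae_*|\le K_3$. Hence $\cond A\le K_3^2$. As $\det A=1$, both $|A|$ and $|A^{-1}|$ are at most $M_0=K_3^2$. By \eqref{cauchy} the vorticity stays bounded up to time $\min\{c_0,T^*\}$, and therefore $T^*>c_0$.
\end{proof}

\section{Two axisymmetric flows}\label{S5}

We use the notation
\begin{gather*}
r=|x|,\qquad\theta=x/r,\qquad x^\perp=(-x_2,x_1,0),\qquad\varrho=|x^\perp|,\\
D=r\partial_r,\qquad S=\mathrm{diag}(-1,-1,2),\qquad\kappa(x)=\frac3{8\pi}\frac{\varrho^2x_3}{r^5}.
\end{gather*}
Let $\mathscr R$ be the space of real functions $g(r)$ with $g(|x|)\in\Sc$, and let $\mathscr R_0=\{g\in\mathscr R:g(0)=0\}=r^2\mathscr R$. For $g\in\mathscr R$ and $k\in\mathscr R_0$ define
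\begin{equation}\label{ug}
u_g=\curl(g\,x_3x^\perp)=g\,Sx+Dg\;x_3\Big(e_3-\frac{x_3x}{r^2}\Big),\qquad v_k=k\,\theta_3^2\,x^\perp .
\end{equation}
Both fields are in $\Sc_\sigma$; for $v_k$ use radial cutoffs. Both are axisymmetric and invariant under reflection in the plane $x_3=0$. The field $u_g$ has no swirl, and
\begin{equation}\label{hg}
\curl u_g=h\,\theta_3\theta^\perp,\qquad h=-(D+5)Dg,\qquad\int_0^\infty h\,\frac{dr}r=5g(0).
\end{equation}

For an axisymmetric solution put $\varpi=u\cdot x^\perp/\varrho^2$ and $\Omega=\omega\cdot x^\perp/\varrho^2$. The equations then read (see \cite{MB})
\begin{equation}\label{axi}
(\partial_t+u\cdot\nabla)(\varrho^2\varpi)=0,\qquad(\partial_t+u\cdot\nabla)\Omega=\partial_3(\varpi^2).
\end{equation}
The flows starting from $u_g$ and $v_k$ fix the origin and preserve the axis. So, on the time interval of Proposition \ref{BL}, the quantities $r$ and $\varrho$ change along trajectories by at most a factor $M_0$.

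For a function $h$ on $(0,\infty)$ set
\[
Q(h)=\Big(\int_0^\infty h^2\,\frac{dr}r\Big)^{1/2},\qquad
h^*(r)=\sup_{r'>0}|h(r')|\min\Big\{\frac r{r'},\frac{r'}r\Big\}^{1/2}.
\]
Then $h^{**}=h^*$, and in particular $h^*$ has comparable values at comparable radii. For $h\in\mathscr R_0$, the one-dimensional Sobolev inequality in the variable $\log r$ gives the second of the bounds
\begin{equation}\label{star}
\sup h^*\le Q(h^*)\le C\big(Q(h)+Q(Dh)\big),
\end{equation}
and the first is immediate for any $h$. We also use the heat semigroup in $\log r$,
\[
e^{sD^2}g(r)=\int_\R g(e^\tau r)\,\gamma_s(\tau)\,d\tau,\qquad\gamma_s(\tau)=(4\pi s)^{-1/2}e^{-\tau^2/4s}.
\]
It preserves $\mathscr R$ and the value $g(0)$. By \eqref{sim}, for $0<s\le3$,
\begin{equation}\label{heat}
\|u_{e^{sD^2}g}\|\le C\|u_g\|,\qquad\|v_{e^{sD^2}k}\|\le C\|v_k\| .
\end{equation}

\subsection{Flows without swirl}
The approximation \eqref{key} below is of the kind introduced by Kiselev and \v Sver\'ak \cite{KS}; compare also \cite{El,JK}. No sign is imposed on the vorticity.

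\begin{lem}\label{noswirl}
For $g\in\mathscr R$ and $h$ as in \eqref{hg}, we have $|g(0)|\le C\big(\|u_g\|+Q(h^*)\big)$.
\end{lem}

\begin{proof}
Put $P(r)=\int_r^\infty h(r')\,dr'/r'$, so that $P(0)=5g(0)$. Let $p>0$ be a constant, depending only on $M_0$, to be specified below. Suppose that the lemma is false. Then for arbitrarily small $\varepsilon>0$ we can find $g$ such that, after multiplication by a real number,
\[
\|u_g\|+Q(h^*)\le\varepsilon,\qquad\sup|P|=p+1,\qquad P(r_0)\ge p\ \text{ for some }r_0>0 .
\]
For $\varepsilon\le c_0$, Proposition \ref{BL} applies on $[0,1]$ to the solution with data $u_g$. By \eqref{cauchy}, $|\omega(t,\eta(t,y))|\le M_0|h(|y|)|$.

Let $\mathcal K(x)\omega=\omega\times x/(4\pi|x|^3)$ be the Biot--Savart kernel. Since $u(t,0)=0$,
\[
u(t,x)=\int\big[\mathcal K(x-\eta(t,y))-\mathcal K(-\eta(t,y))\big]\,\omega(t,\eta(t,y))\,dy .
\]
Fix $r>0$ and let $|x|\le M_0r$. Recall that $|h(|y|)|\le h^*(r)\max\{r/|y|,|y|/r\}^{1/2}$. The region $|y|\le2M_0^2r$ therefore contributes $O(rh^*(r))$. Outside this region we expand the bracket to first order in $x$. The remainder is $O(r^2|y|^{-4})$, and it also contributes $O(rh^*(r))$. At the same cost we may extend the integral of the linear term to $|y|>r$.

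The resulting matrix is the velocity gradient at the origin induced by the vorticity carried by the particles with $|y|>r$. By symmetry and incompressibility it is a multiple of $S$. Computing its last entry, and using that $\Omega$ is transported, we find
\begin{equation}\label{key}
u(t,x)=\sigma(t,r)\,Sx+O(rh^*(r)),\qquad
\sigma(t,r)=\int_{|y|>r}h(|y|)\frac{y_3}{|y|^2}\,\kappa(\eta(t,y))\,dy .
\end{equation}

Let $a(t,r)=\int_0^t\sigma(\tau,r)\,d\tau$ and $a_1=\log(M_0+1)$. As long as $|a|\le a_1+1$, integrating \eqref{key} along trajectories gives
\begin{equation}\label{aff}
|\eta(t,y)-e^{a(t,r)S}y|\le Crh^*(r)\qquad(|y|=r).
\end{equation}
This implies $e^{|a|}\le|e^{aS}|\le M_0+C\varepsilon$. For small $\varepsilon$, a continuity argument shows that $|a|\le a_1$ and that \eqref{aff} holds for all $t\in[0,1]$ and $r>0$.

Since $\kappa$ is homogeneous of degree $-2$,
\[
D\sigma(t,r)=-h(r)\int_{S^2}\theta_3\,\kappa\big(\eta(t,r\theta)/r\big)\,d\theta
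=-h(r)F(a(t,r))+O\big(h^*(r)^2\big),
\]
where $F(a)=\int_{S^2}\theta_3\kappa(e^{aS}\theta)\,d\theta$ is smooth and positive. Modify $F$ outside $[-a_1,a_1]$ so that $F,F',F''$ are bounded and $F\ge c_F>0$ on $\R$. We now fix $p=(a_1+1)/c_F$.

Regard $a(r)=a(\cdot,r)$ as a curve in $C[0,1]$, and define on this space the vector field $\mathcal V(a)(t)=\int_0^tF(a(\tau))\,d\tau$. Since $DP=-h$, we have shown that
\[
Da=(DP)\,\mathcal V(a)+O\big((h^*)^2\big)\qquad\text{in }C[0,1].
\]
The field $\mathcal V$ is $C^1$ with bounded derivative. So it has a global flow $\Phi_s$, whose differential satisfies $\|d\Phi_s\|\le e^{C|s|}$. Put $z(r)=\Phi_{-P(r)}(a(r))$. The identity $d\Phi_s(a)\mathcal V(a)=\mathcal V(\Phi_s(a))$ gives
\[
Dz=d\Phi_{-P}(a)\big[Da-(DP)\mathcal V(a)\big].
\]
As $z(r)\to0$ when $r\to\infty$, we conclude that
\[
\|z(r)\|_{C[0,1]}\le Ce^{C(p+1)}Q(h^*)^2<1
\]
for small $\varepsilon$. But $\frac d{ds}\Phi_s(z)(1)\ge c_F$. Hence
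\[
a(1,r_0)=\Phi_{P(r_0)}(z(r_0))(1)>c_Fp-1=a_1,
\]
which contradicts $|a|\le a_1$.
\end{proof}

We need a version of this estimate for more general fields. Define
\[
h_u(r)=\frac{15}{8\pi}\int_{S^2}\curl u(r\theta)\cdot\theta_3\theta^\perp\,d\theta .
\]
Thus $h_u\,\theta_3\theta^\perp$ is the orthogonal projection of $\curl u$, on each sphere, onto the field $\theta_3\theta^\perp$.

\begin{lem}\label{proj}
If $u\in H^\infty$ is divergence free and $\curl u\in\Sc$, then
\[
\Big|\int_0^\infty h_u\,\frac{dr}r\Big|\le C\big(\|u\|+Q(h_u^*)\big).
\]
\end{lem}

\begin{proof}
The fields $\theta\times\Sigma\theta$, with $\Sigma$ symmetric and traceless, form an irreducible representation of $O(3)$ containing $\theta_3\theta^\perp$. It occurs exactly once in $L^2(S^2,\R^3)$. Indeed, the five-dimensional representation of $SO(3)$ occurs once among the fields whose components are spherical harmonics of degree $l$, for each $l=1,2,3$, and only $l=2$ gives even fields.

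By Schur orthogonality, the projection onto $\theta_3\theta^\perp$ is therefore an average of the action of $O(3)$ against a bounded density. Averaging the fields $O^{-1}u\circ O$ accordingly and using \eqref{sim}, we get a divergence free $\tilde u\in H^\infty$ with
\[
\curl\tilde u=h_u\theta_3\theta^\perp\in\Sc,\qquad\|\tilde u\|\le C\|u\| .
\]
The function $h(r)=h_u(r)-32h_u(2r)$ lies in $\mathscr R_0$ and satisfies $\int_0^\infty hr^4dr=0$. Hence
\[
g(r)=\int_r^\infty s^{-6}\int_0^sh(\tau)\tau^4\,d\tau\,ds
\]
lies in $\mathscr R$ and solves $-(D+5)Dg=h$. Comparing curls gives $u_g=\tilde u-16\tilde u(2\cdot)$. Since $5g(0)=-31\int h_u\,dr/r$, Lemma \ref{noswirl} completes the proof.
\end{proof}

\subsection{Flows with swirl}
The swirl enters \eqref{axi} only through its square. It therefore creates strain of one sign at the origin, however the profile $k$ oscillates.

\begin{lem}\label{swirl}
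For $k\in\mathscr R_0$ we have $Q(e^{2D^2}k)\le C\|v_k\|$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $k\neq0$, and put $\bar k=(|k|+|Dk|)^*$ and $\Theta=Q(\bar k)$. We claim that
\begin{equation}\label{cubic}
Q(k)^3\le C\big(\|v_k\|+\sup\bar k\big)\,\Theta^2 .
\end{equation}
Let $u$ be the solution with data $v_k$, for $0\le t\le c_0/\|v_k\|$. By \eqref{cauchy} its vorticity is a Schwartz function. By Proposition \ref{BL}, \eqref{cauchy} and \eqref{axi},
\[
|\omega(t,x)|+|\varpi(t,x)|\le C\bar k(r).
\]
The component of $\omega$ in the direction of $\nabla\varrho$ is $-\varrho\,\partial_3\varpi$. Hence $|\partial_3(\varpi^2)|\le C\bar k^2/\varrho$. Since $\Omega(0)=0$, integration along trajectories gives
\begin{equation}\label{Om}
\varrho\,|\Omega(t,x)|\le Ct\,\bar k(r)^2 .
\end{equation}

The meridional velocity $u'=u-\varpi x^\perp$ is divergence free, has vorticity $\Omega x^\perp$ and vanishes at the origin. Split its Biot--Savart integral at radius $2|x|$ and use \eqref{Om} and $\sup\bar k\le\Theta$. This gives
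\[
|u'(t,x)|\le Ct\,\Theta^2r .
\]

Consider $\sigma(t)=\int\Omega\kappa\,dx=\frac15\int h_{u(t)}\,dr/r$. By \eqref{axi},
\[
\dot\sigma=\int\Omega\,u'\cdot\nabla\kappa\,dx-J(t),\qquad J(t)=\int\varpi^2\,\partial_3\kappa\,dx .
\]
There are no boundary terms at the origin, because $u'$ and $\varpi$ vanish there. Since $|\nabla\kappa|\le C\varrho r^{-4}$, the first integral is $O(t^2\Theta^4)$.

To estimate $J$, note that $\partial_3\kappa=\frac3{8\pi}\varrho^2r^{-5}(1-5\theta_3^2)$. So $G=\varrho^{-4}\partial_3\kappa$ satisfies $|\nabla G|\le C\varrho^{-3}r^{-5}$. By \eqref{axi},
\[
J(t)=\int\big(\varrho^2\varpi\big)^2(0,y)\;G(\eta(t,y))\,dy .
\]
As $G$ is axisymmetric, its derivative along a trajectory is $u'\cdot\nabla G$. Hence $|\dot J|\le Ct\Theta^4$. Finally,
\[
J(0)=\frac32\,Q(k)^2\int_0^1s^4(1-s^2)(1-5s^2)\,ds=-\frac{16}{105}\,Q(k)^2 .
\]
We have proved that
\begin{equation}\label{lower}
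\sigma(t)\ge\tfrac{16}{105}\,t\,Q(k)^2-Ct^3\Theta^4 .
\end{equation}

On the other hand, \eqref{Om} gives $|h_{u(t)}|\le Ct(\sup\bar k)\,\bar k$. So Lemma \ref{proj} and \eqref{H} yield
\begin{equation}\label{upper}
\sigma(t)\le C\big(\|v_k\|+t\,\Theta\sup\bar k\big).
\end{equation}
Take $t=c_1Q(k)/\Theta^2$, with $c_1$ so small that the right side of \eqref{lower} is at least $tQ(k)^2/10$. If $t\le c_0/\|v_k\|$, then \eqref{cubic} follows from \eqref{lower}, \eqref{upper} and $Q(k)\le\Theta$. Otherwise $\Theta^2\le C\|v_k\|Q(k)$. Then $Q(k)\le\Theta\le C\|v_k\|$, and \eqref{cubic} holds again.

\emph{Step 2.} Let $k_0=e^{D^2}k$. The function $\Gamma(\theta)=\theta_1(\theta_3^2-\frac15)$ is the degree three part of $\theta_1\theta_3^2$. Hence $\varphi(x)=r^{-4}\gamma_1(\log r)\Gamma(\theta)$ is a Schwartz function orthogonal to all affine functions, and
\[
\big\langle(v_k)_2,\varphi(\cdot/\lambda)\big\rangle=\|\Gamma\|_{L^2(S^2)}^2\,\lambda^4k_0(\lambda)\qquad(\lambda>0).
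\]
Replacing $\gamma_1$ by $-\gamma_1'$ gives the same formula for $Dk_0$. So \eqref{zygm} shows that
\[
\sup\big(|k_0|+|Dk_0|\big)\le C\|v_k\| .
\]

\emph{Step 3.} For $0<s\le1$ put $k_s=e^{sD^2}k_0$ and $q(s)=Q(k_s)$. By Step 2 and \eqref{heat}, $\|v_{k_s}\|+\sup\overline{k_s}\le C\|v_k\|$. By \eqref{star} and Plancherel's theorem in $\log r$,
\[
Q(\overline{k_s})\le C\sum_{j=0}^2Q(D^jk_s)\le Cs^{-1}q(s/2).
\]
Applying \eqref{cubic} to $k_s$, we obtain $q(s)^3\le C\|v_k\|s^{-2}q(s/2)^2$. The number $m=\sup_{0<s\le1}s^2q(s)$ is at most $Q(k)<\infty$, and it satisfies $m^3\le C\|v_k\|m^2$. Thus $q(1)\le m\le C\|v_k\|$, which is the assertion.
\end{proof}

Together, the two flows control $g(0)$ by the norm alone.

\begin{prop}\label{prof}
Let $g\in\mathscr R$, and let $k=Dg$ or $k=(D-2)(D+3)Dg$. Then
\[
|g(0)|\le C\big(\|u_g\|+\|v_k\|\big).
\]
\end{prop}

\begin{proof}
Put $\tilde g=e^{3D^2}g$ and $\tilde h=-(D+5)D\tilde g$. We have $|(i\tau-2)(i\tau+3)|\ge1$ for real $\tau$. So \eqref{star}, Plancherel's theorem and Lemma \ref{swirl} give
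\[
Q(\tilde h^*)\le CQ(e^{2D^2}k)\le C\|v_k\| .
\]
Apply Lemma \ref{noswirl} to $\tilde g$, and use $\tilde g(0)=g(0)$ and \eqref{heat}.
\end{proof}

\section{Proof of Theorem \ref{T1}: the Lipschitz bound}\label{S6}

It remains to produce the fields $u_g$ and $v_k$ from an arbitrary element of the space, without increasing the norm by more than a constant factor. Let $\|f\|_{X,m}$ be the sum of the $X$ norms of $Z_1\cdots Z_jf$, where $0\le j\le m$ and each $Z_i$ is one of the nine vector fields $x_a\partial_b$. We use two averaging operators.

First, let $\nu$ be a smooth probability density with respect to Haar measure on $GL_3(\R)$, supported in a small neighborhood of $I$. Set
\[
\mathcal Tf=\int f\circ A\;\nu(A)\,dA .
\]
The fields $x_a\partial_b$ generate the action of $GL_3(\R)$, so their derivatives can be moved onto $\nu$. By (c),
\begin{equation}\label{smooth}
\|\mathcal Tf\|_{X,m}\le C_m\|f\|_X\qquad(f\in\Sc).
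\end{equation}

Second, let $H$ and $H'$ be real spherical harmonics of the same degree. By Schur orthogonality, the operator
\begin{equation}\label{sph}
f\longmapsto H'(\theta)\int_{S^2}f(r\theta')H(\theta')\,d\theta'
\end{equation}
is an average of rotations against a bounded density. It therefore preserves $\Sc$ and is bounded for each $\|\cdot\|_{X,m}$.

\begin{proof}[Proof of Theorem \ref{T1} in case {\rm(V)}]
Let $f\in\Sc$ be real, with $\|f\|_X\le1$. Apply \eqref{sph} to $\mathcal Tf$ with $H=\frac3{4\pi}\theta_j$ and $H'=\theta_i$. The result is $g(r)x_i$, where $g\in\mathscr R$ does not depend on $i$, and
\[
g(0)=\partial_j\mathcal Tf(0),\qquad\|gx_i\|_{X,1}\le C\quad(i=1,2,3).
\]
The identity
\[
x_a\partial_b(gx_i)=Dg\,\frac{x_ax_bx_i}{r^2}+\delta_{bi}\,gx_a
\]
shows that each function $Dg\,x_ax_bx_i/r^2$ has bounded $X$ norm. Summing over $a=b$, the same is true of $Dg\,x_i$. By \eqref{ug} we get $\|u_g\|+\|v_{Dg}\|\le C$.

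Proposition \ref{prof} now gives $|\nabla\mathcal Tf(0)|\le C$. But $\nabla\mathcal Tf(0)=\bar A^\top\nabla f(0)$, where $\bar A=\int A\,\nu(A)\,dA$ is close to $I$. By translation invariance, $\|\nabla f\|_\infty\le C\|f\|_X$ for all $f\in\Sc$. This includes \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} in case {\rm(W)}]
Let $H=\theta_1\theta_2$. We first show that
\begin{equation}\label{W}
\Big|\int_0^\infty h\,\frac{dr}r\Big|\le C\|h(r)H(\theta)\|_X\qquad(h\in\mathscr R_0).
\end{equation}
Assume $\|hH\|_X\le1$, and let $\tilde hH$ be the orthogonal projection of $\mathcal T(hH)$ onto $H$ on each sphere. Then $\tilde h\in\mathscr R_0$ and $\|\tilde hH\|_{X,3}\le C$. Also
\[
\int\tilde h\,\frac{dr}r=c_\nu\int h\,\frac{dr}r,\qquad
c_\nu=\|H\|^{-2}_{L^2(S^2)}\iint H\Big(\frac{A\theta}{|A\theta|}\Big)H(\theta)\,d\theta\;\nu(A)\,dA ,
\]
and $c_\nu\ge1/2$ because $\nu$ is supported near $I$.

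Put $g(r)=\int_r^\infty\tilde h\,dr'/r'$ and $k=(D-2)(D+3)Dg$. Since $\curl u_g=(D+5)\tilde h\;\theta_3\theta^\perp$, the bound for \eqref{sph} gives $\|u_g\|\le C$. Next,
\[
x_1\partial_2(\tilde hH)=(D-2)\tilde h\;\theta_1^2\theta_2^2+\tilde h\,\theta_1^2 .
\]
The degree zero part of this function is $\frac1{15}(D+3)\tilde h$. Its degree four part is $(D-2)\tilde h$ times a nonzero harmonic. Using \eqref{sph} again, we see that $kH'$ and $(Dk)H'$ have bounded $X$ norm for each harmonic $H'$ of degree $0$, $2$ or $4$. The components of $\curl v_k$ are linear combinations of such functions, so $\|v_k\|\le C$. Proposition \ref{prof} gives $|g(0)|\le C$, which proves \eqref{W}.

Now let $f\in\Sc$ be real. If $H'$ is a harmonic of degree two, then \eqref{W} and \eqref{sph} give
\[
\Big|\,\mathrm{p.v.}\!\int f(x)\,\frac{H'(\theta)}{r^3}\,dx\Big|\le C\|f\|_X .
\]
If $g_0$ is the radial average of $\mathcal Tf$, then $g_0(0)=f(0)$ and $x_1\partial_2g_0=(Dg_0)H$. So \eqref{W} and \eqref{smooth} also give $|f(0)|\le C\|f\|_X$.

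By the Biot--Savart law, each entry of $\nabla u(0)$ is a linear combination of these two kinds of functionals, applied to the components of $\curl u$. Translation invariance now yields \eqref{lip}.
\end{proof}

\section{Proof of Theorem \ref{T2}: generic non-existence}\label{S7}

We superpose distant solutions, as in the noncompact construction of \cite{BL1}, and apply Baire's theorem. Call a weak solution \emph{admissible} if it is as in Theorem \ref{T2}. We use weak--strong stability \cite{Wi}: if $u$ is admissible and $U$ is an $H^\infty$ solution, then on their common interval
\begin{equation}\label{ws}
\|u(t)-U(t)\|_2\le\|u(0)-U(0)\|_2\,\exp\int_0^t\|\nabla U\|_\infty\,d\tau .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
By lower semicontinuity, the divergence free $L^2$ fields with $\|u\|<\infty$ form a Banach space under $\|u\|+\|u\|_2$. The space $\mathscr X$ is the closure of $C^\infty_{c,\sigma}$ in it.

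For $j\geq1$, consider the set of $u_0\in\mathscr X$ such that every admissible solution on $[0,1/j]$ with data $u_0$ has $\|u(t)\|>j$ at some time. Let $\mathscr G_j$ be the interior of this set. We claim that $\mathscr G_j$ is dense.

Let $V_0\in C^\infty_{c,\sigma}$, with solution $V$, and let $\varepsilon>0$. By Theorem \ref{T1} there are $U_0\in C^\infty_{c,\sigma}$ with $\|U_0\|<\varepsilon$ and a time $t<\min\{1/j,T^*(V_0),T^*(U_0)\}$ such that $\|U(t)\|>j+1$. By \eqref{fatou} there is a Schwartz field $\Psi$ with
\[
|\langle U(t),\Psi\rangle|>j+1,\qquad|\langle u,\Psi\rangle|\le\|u\|\ \text{ for all }u .
\]
As $|z|\to\infty$, the field $\bar u=V+U(\cdot-z)$ solves \eqref{E} on $[0,t]$ up to an error that tends to zero uniformly in $L^4$. Also $\langle V(t),\Psi(\cdot-z)\rangle\to0$. By Lemma \ref{stab}, for large $|z|$ the solution $u^z$ with data $V_0+U_0(\cdot-z)$ exists on $[0,t]$ and satisfies
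\[
|\langle u^z(t),\Psi(\cdot-z)\rangle|>j .
\]
By \eqref{ws}, the same inequality holds for every admissible solution whose data are close enough to $u^z(0)$ in $L^2$. Hence $u^z(0)\in\mathscr G_j$. Since $\|u^z(0)-V_0\|<\varepsilon$, the claim is proved.

The intersection of the $\mathscr G_j$ is a dense $G_\delta$ set. For data in it, every admissible solution on $[0,T]$ has $\sup_t\|u(t)\|=\infty$. Weak continuity makes $t\mapsto\|u(t)\|$ lower semicontinuous, so the essential supremum is infinite as well.
\end{proof}

\section{Appendix: Stability of approximate solutions}

\begin{proof}[Proof of Lemma \ref{stab}]
Consider a time interval $[0,t]\subset[0,T]$ on which $u$ exists and $\|\nabla u\|_\infty\le\Lambda+1$. Constants below depend only on $\Lambda$ and $T$.

We have the Schauder estimate $[\nabla u]_{1/2}\le C[\omega]_{1/2}$ and the product bound $[\omega\cdot\nabla u]_{1/2}\le C\|\nabla u\|_\infty[\nabla u]_{1/2}$. So the vorticity equation and Gronwall's inequality give $[\nabla u]_{1/2}\le C$.

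The difference $e=u-\bar u$ solves
\[
e_t+u\cdot\nabla e+e\cdot\nabla\bar u+\nabla\pi=-\mathbb P(\bar u_t+\bar u\cdot\nabla\bar u),
\qquad-\Delta\pi=\dv\big(e\cdot\nabla(u+\bar u)\big).
\]
The Calder\'on--Zygmund inequality gives $\|\nabla\pi\|_4\le C\|e\|_4$. Hence $\|e\|_4\le C\delta$ by Gronwall's inequality. By interpolation,
\[
\|\nabla e\|_\infty\le C\|e\|_4^{2/9}[\nabla e]_{1/2}^{7/9}\le C\delta^{2/9}.
\]
If $\delta_0$ is small, the right side is at most $1/2$, so that $\|\nabla u\|_\infty\le\Lambda+1/2$. A continuity argument and the criterion of \cite{BKM} extend these bounds to all of $[0,T]$.
\end{proof}

\end{document}
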